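\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fH}{\mathfrak H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Non-Abundant Foliations]{Non-Abundant Foliations that do not
Come from Polydiscs}
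\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a projective surface the only foliations that violate abundance are
the Hilbert modular ones. We show that in higher dimension quotients of
polydiscs no longer account for the failure of abundance. We give an
explicit foliation by curves on the blow-up of $\PP^4$ in sixteen points
that has canonical singularities, a nef canonical bundle of numerical
dimension $3$ and no pluricanonical forms, and that lies in no foliation
of rank $2$ or $3$, even on a finite cover. We also give regular
examples of arbitrarily large numerical dimension, and examples without
invariant subvarieties.
\end{abstract}

\maketitle

\section{Introduction}
The birational geometry of a foliation $\cF$ is governed by its
canonical bundle $K_\cF$, much as that of a variety is, and a large part
of the minimal model program has been carried over to foliations, cf.\
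\cite{McQ,CS,CMS}. One part that does not carry over is abundance. The
two tautological foliations of a Hilbert modular surface have numerical
dimension $1$ and admit no pluricanonical forms at all.

On surfaces this is the only exception. By a theorem of Brunella and
McQuillan \cite{Br1,Br2,McQ}, a foliation with canonical singularities
whose Kodaira dimension differs from its numerical dimension is
birational to a Hilbert modular foliation. Several results in higher
dimension point the same way. Touzet \cite{Touzet} proved that a
foliation of codimension one whose conormal bundle is pseudo-effective
and not abundant is pulled back from a quotient of a polydisc. Golota
\cite{Golota} found that a foliation of codimension one and algebraic
rank one on a threefold of general type comes from a Hilbert modular
surface, provided that its singularities are canonical and $K_\cF$ is
not big. One is thus led to ask whether polydiscs are responsible for
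every failure of abundance for $K_\cF$. To our knowledge this has been
open, already for foliations by curves.

In this paper we show that the answer is no. The main example is easy to
write down. It is the foliation of $\PP^4$ given by the gradient of
$$
z_1^4+\cdots+z_6^4\qquad\hbox{on the hyperplane}\qquad z_1+\cdots+z_6=0 .
$$
In Theorem \ref{main} we prove that after blowing up sixteen points its
singularities are canonical, its canonical bundle is nef of numerical
dimension $3$, and its Kodaira dimension is $-\infty$. We also prove
that it is not contained in a foliation of rank $2$ or $3$, and that
this remains true on every generically finite cover. So it does not come
from a polydisc, in the wide sense of Definition \ref{polydisc}, and it
does not lie over any foliated surface or threefold. The canonical class
is computed in Section \ref{degreethree}, and in Section \ref{sixteen}
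it is shown to be nef by reduction modulo $2$. In Section \ref{periods}
we interpret pluricanonical forms as vector-valued Siegel modular forms
of genus $2$, in a weight where these vanish.

The Siegel upper half space can be replaced by any irreducible bounded
symmetric domain of rank at least $2$. Compact quotients then give
regular foliations with Kodaira dimension $-\infty$ and numerical
dimension $2h^\vee-3$, where $h^\vee$ is the dual Coxeter number
(Theorem \ref{regular}). In Theorem \ref{intermediate} we determine all
foliations that contain one of these on some cover, and conclude that
none of them comes from a polydisc. The last section gives examples in
which every leaf is dense, so that polydiscs cannot enter through an
invariant subvariety either. We do not attempt to classify the
non-abundant foliations, and the case of threefolds is left open.

\begin{remark}
Two ingredients are known in other contexts. The manifolds of Theorem
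\ref{regular} are the characteristic bundles of Mok \cite{Mok1,Mok2}.
The semi-positivity of their tautological line bundle and the vanishing
of its sections belong to his work on metric rigidity, which was applied
to jet differentials in \cite{DR}. We read this line bundle as the
canonical bundle of a foliation and include the short proofs. The
foliation of $\PP^4$ is a birational model of the isoperiodic foliation
in genus $2$, whose dynamics was studied by McMullen \cite{McM1,McM2}.
Explicit plane models of some Hilbert modular foliations were found by
Mendes and Pereira \cite{MendesPereira}.
\end{remark}

\section{Preliminaries}\label{prelim}
Varieties are defined over $\CC$, except in Section \ref{sixteen}. A
foliation by curves $\cF$ on a smooth variety $X$ is a saturated
subsheaf $T_\cF\subset T_X$ of rank one. It is invertible, and its dual
is the canonical bundle $K_\cF$. A local generator of $T_\cF$ is a
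vector field whose zero set has codimension at least two. These zeros
are the singular points of $\cF$, and $\cF$ is called regular if there
are none.

If $p\colon Y\to X$ is a dominant, generically finite morphism of smooth
varieties, then $\cF$ pulls back to a foliation $p^*\cF$. A local
generator $v$ lifts to a meromorphic vector field $gw$, with $w$ a local
generator of $T_{p^*\cF}$, and locally
$$
K_{p^*\cF}-p^*K_\cF=-{\rm div}(g).
$$
The singularities of $\cF$ are {\sl canonical} if this divisor is
effective for all birational $p$.

Suppose that $X$ is projective, that $\cF$ has canonical singularities
and that $K_\cF$ is nef. We write $\kappa(\cF)$ for the Iitaka dimension
of $K_\cF$, and $\nu(\cF)$ for the largest $r$ such that $K_\cF^r$ is
not numerically trivial. The foliation is {\sl abundant} if
$\kappa(\cF)=\nu(\cF)$.

The following criterion is a special case of results of McQuillan and
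Panazzolo \cite{MP}. Since we need it for maps that are not birational
we give a proof.

\begin{lemma}\label{criterion}
Suppose that at every singular point of $\cF$ the eigenvalues of the
linear part of a local generator, counted with multiplicity, satisfy one
of the following conditions:
\begin{enumerate}
\item[i)] exactly one of them is non-zero;
\item[ii)] there are two non-zero ones whose quotient is not a positive
real number.
\end{enumerate}
Then $K_{p^*\cF}-p^*K_\cF$ is effective for every dominant, generically
finite morphism $p\colon Y\to X$ from a smooth variety. In particular,
$\cF$ has canonical singularities.
\end{lemma}

\begin{proof}
Assume that the lift $\tilde v$ of a local generator $v$ vanishes along
a divisor. At a general point $y$ of this divisor we have
$\tilde v=tw$, with $t$ a local coordinate and $w$ holomorphic. Put
$x=p(y)$. The map $p^*\colon\hat\cO_{X,x}\to\hat\cO_{Y,y}$ is injective
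because the Jacobian of $p$ is not identically zero, and it intertwines
$v$ and $\tilde v$. It follows that $v$ vanishes at $x$.

Both derivations preserve the powers of the maximal ideals. So they have
formal Jordan decompositions, and $p^*$ intertwines the semisimple parts
$v_s$ and $\tilde v_s$. Choose formal coordinates $x_1,\ldots,x_n$ with
$v_s(x_i)=\lambda_ix_i$. The linear part of $\tilde v$ has eigenvalues
$c,0,\ldots,0$, where $c$ is the value of $w(t)$ at $y$. Hence all
eigenvalues of $\tilde v_s$ on $\hat\cO_{Y,y}$, and in particular the
$\lambda_i$, lie in $\ZZ_{\geq0}\,c$. This excludes ii). We may thus
assume that $\lambda_1\neq0$ and $\lambda_2=\cdots=\lambda_n=0$, and
then $c\neq0$.

Now $w$ is transverse to $t=0$, so it has first integrals
$y_2,\ldots,y_n$ that form a system of coordinates together with $t$.
These are killed by $\tilde v$, hence by $\tilde v_s$. After a formal
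change of $t$ we have $\tilde v_s=ct\,\partial/\partial t$. The kernel
of $\tilde v_s$ is therefore $\CC[[y_2,\ldots,y_n]]$, and $\tilde v$
vanishes on it. This gives $v(x_i)=0$ for $i\geq2$, that is,
$v=a\,\partial/\partial x_1$ with $a$ a non-unit. But the zero set of
$v$ has codimension at least two.
\end{proof}

We close this section by saying which foliations we regard as explained
by polydiscs. By a {\sl cover} of $X$ we mean a dominant, generically
finite rational map $X'\dashrightarrow X$. Let $\fH$ be the upper half
plane and let $\Lambda\subset{\rm PSL}(2,\RR)^r$ be an irreducible
torsion-free lattice, with $r\geq2$. If $w_1,\ldots,w_r$ are the
coordinates of $\fH^r$, then each equation $dw_j=0$ defines an algebraic
foliation of codimension one on the quasi-projective variety
$\Lambda\backslash\fH^r$.

\begin{definition}\label{polydisc}
A foliation $\cF$ on $X$ {\sl comes from a polydisc} if there are a
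cover $p\colon X'\dashrightarrow X$, a rational map
$\varphi\colon X'\dashrightarrow\Lambda\backslash\fH^r$ and an index $j$
such that $\varphi^*dw_j$ is not zero and vanishes on $p^*\cF$.
\end{definition}

The map $\varphi$ need not be dominant. This class contains the Hilbert
modular foliations in all dimensions. It is stable under covers and
finite quotients, and it contains every foliation that admits a dominant
map, sending leaves into leaves, to one of its members.

\section{A Foliation of Degree Three}\label{degreethree}
Let $W\subset\CC^6$ be the hyperplane $z_1+\cdots+z_6=0$ and put
$p_k=\sum z_i^k$. The vector field
\begin{equation}\label{field}
v=\sum_{i=1}^6\Bigl(z_i^3-\frac{p_3}{6}\Bigr)\frac{\partial}{\partial z_i}
\end{equation}
is the gradient of $p_4/4$ on $W$. It is homogeneous and defines a
foliation by curves on $\PP(W)=\PP^4$ that is invariant under the
symmetric group $\mathfrak S_6$. The points
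$$
(1:1:1:1:1:-5)\qquad{\rm and}\qquad(1:1:1:-1:-1:-1)
$$
have orbits of length $6$ and $10$. Let $X$ be the blow-up of $\PP^4$ in
these sixteen points, with exceptional divisors $E_1,\ldots,E_{16}$ and
hyperplane class $H$, and let $\cF$ be the induced foliation on $X$.

\begin{theorem}\label{main}
The foliation $\cF$ has the following properties.
\begin{enumerate}
\item[i)] Its singularities are canonical and
$K_\cF=2H-E_1-\cdots-E_{16}$.
\item[ii)] The bundle $K_\cF$ is nef and $\nu(\cF)=3$.
\item[iii)] We have $H^0(X,K_\cF^{\otimes k})=0$ for all $k\geq1$.
\item[iv)] On no cover of $X$ is the pull-back of $\cF$ contained in a
foliation of rank $2$ or $3$.
\end{enumerate}
In particular, $\cF$ is not abundant and does not come from a polydisc.
\end{theorem}

We prove i) here. The other three parts are proved in Sections
\ref{sixteen}, \ref{periods} and \ref{between}.

A point $[z]\in\PP(W)$ is singular if $v(z)=\lambda z$ for some
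$\lambda$. This says that all $z_i$ are roots of a monic cubic $q$
without quadratic term. Indeed, if $q=x^3-\lambda x-\mu$ vanishes at the
$z_i$, then summation gives $\mu=p_3/6$. The linear part at such a point
is the endomorphism of $W/\CC z$ induced by $Dv-\lambda$, that is, by
\begin{equation}\label{linear}
w\longmapsto{\rm pr}\bigl(q'(z_1)w_1,\ldots,q'(z_6)w_6\bigr),
\end{equation}
where ${\rm pr}\colon\CC^6\to W$ is the projection along $(1,\ldots,1)$.

\begin{lemma}\label{singular}
Up to the action of $\mathfrak S_6$, the singular points on $\PP^4$ and
the eigenvalues of \eqref{linear} are as in the following table, where
$a,b,c$ are distinct, $a+b+c=0$ and $q=(x-a)(x-b)(x-c)$ in the last row.
In the first two rows the linear part is a scalar.
\end{lemma}

\begin{center}
\begin{tabular}{|c|c|}
\hline
point & eigenvalues\\
\hline
$(1:1:1:1:1:-5)$ & $-18,\,-18,\,-18,\,-18$\\
$(1:1:1:-1:-1:-1)$ & $2,\,2,\,2,\,2$\\
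$(1:1:1:1:-2:-2)$ & $0,\,0,\,0,\,9$\\
$(0:0:0:0:1:-1)$ & $-1,\,-1,\,-1,\,1$\\
$(a:a:b:b:c:c)$ & $q'(a),\,q'(b),\,q'(c),\,0$\\
\hline
\end{tabular}
\end{center}

\begin{proof}
If a value $a$ occurs $m$ times among the $z_i$, the vectors of $W$
supported in these $m$ places form a space of dimension $m-1$ on which
\eqref{linear} is multiplication by $q'(a)$.

Every point whose coordinates take two values $a,b$ is singular, with
$q=(x-a)(x-b)(x+a+b)$, and the spaces just described span $W/\CC z$.
This gives the first three rows.

If there are three values $a,b,c$, then $a+b+c=0$. The multiplicities
$(3,2,1)$ would give $3a+2b+c=0$, hence $a=c$, so they do not occur. The
multiplicities $(4,1,1)$ give $a=0$, and we may take $q=x^3-x$. The
vector $(1,1,1,1,-2,-2)$ is then fixed by \eqref{linear}. The
multiplicities $(2,2,2)$ impose no further condition. These points lie
on fifteen lines of singularities, and the direction of the line
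accounts for the eigenvalue $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part {\rm i)}]
The field \eqref{field} defines a section of $T_{\PP^4}(2)$ whose zero
set has dimension one. So the canonical bundle of the foliation on
$\PP^4$ is $\cO(2)$.

At each of the sixteen points there is a local generator of the form
$\sum x_i\,\partial/\partial x_i$ plus terms of higher order. In the
chart $x_1=t$, $x_j=ty_j$ of the blow-up it becomes $tw$, where $w$ is
holomorphic and $w(t)=1$ along $t=0$. Hence $\cF$ is regular along the
$E_i$ and $K_\cF=2H-\sum E_i$.

The remaining singular points are those of the last three rows of the
table. The third row satisfies condition i) of Lemma \ref{criterion} and
the fourth satisfies condition ii). The fifth satisfies ii) as well,
because
$$
\frac1{q'(a)}+\frac1{q'(b)}+\frac1{q'(c)}=0 .
$$
So the singularities are canonical.
\end{proof}

\section{The Sixteen Points}\label{sixteen}
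The class $2H-\sum E_i$ would be nef for an obvious reason if the
sixteen points were the intersection of four quadrics. Over $\CC$ they
lie on no quadric at all, as we shall see. But they do form such an
intersection modulo $2$. For the use of finite fields in the study of
explicit blow-ups we refer to Totaro \cite{Totaro}.

\begin{proof}[Proof of Theorem \ref{main}, part {\rm ii)}]
We identify $W$ with $M\otimes\CC$, where $M=\ZZ^6/\ZZ(1,\ldots,1)$. The
sixteen points are represented by the vectors with entries $0$ and $1$
in which $1$ occurs once or three times. On $M/2M\cong\FF_2^5$ the
linear form $s=\sum z_i$ is well defined, and our points reduce to the
sixteen distinct vectors with $s=1$. Complete $s$ to a system of
coordinates $s,y_1,\ldots,y_4$ over $\FF_2$. Then the reductions are cut
out, as a scheme, by the four quadrics
$$
y_j(y_j+s),\qquad j=1,\ldots,4 .
$$

Our points thus extend to disjoint sections of $\PP^4$ over the local
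ring $\ZZ_{(2)}$. Blowing them up gives a smooth projective model of
$X$, with a line bundle $L=2H-\sum E_i$ that is globally generated on
the special fibre. Let $A$ be a relatively ample line bundle. For every
$k\geq0$ the bundle $kL+A$ is ample on the special fibre. Since
ampleness is an open condition, it is ample on $X$. Hence $L$ is nef on
$X$. Finally $L^4=2^4-16=0$ and $L^3\cdot H=8$, so $\nu(\cF)=3$.
\end{proof}

\section{Periods of Curves of Genus Two}\label{periods}
To a vector $z\in W$ with distinct coordinates we attach the curve and
the holomorphic differential
$$
y^2=\prod_{i=1}^6(x-z_i),\qquad\omega=\frac{dx}{y}.
$$
Let $\Pi(z)\in\CC^4$ be the vector of periods of $\omega$ over a locally
constant symplectic basis of homology. Rescaling $z$ rescales $\Pi(z)$.

\begin{lemma}\label{isoperiodic}
We have $v(\Pi)=-\frac12\,p_2\,\Pi$. So the point $[\Pi]\in\PP^3$ is
constant along the leaves of $\cF$.
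\end{lemma}

\begin{proof}
Put $A(x)=x^3-p_3/6$, so that $v(z_i)=A(z_i)$. Then
$$
v\Bigl(\frac1y\Bigr)+\frac{\partial}{\partial x}\Bigl(\frac Ay\Bigr)
=\frac1y\Bigl(3x^2-\frac12\sum_{i=1}^6\frac{A(x)-A(z_i)}{x-z_i}\Bigr)
=-\frac{p_2}{2y},
$$
since the sum equals $\sum(x^2+xz_i+z_i^2)=6x^2+p_2$. Now integrate over
a closed cycle.
\end{proof}

We describe this foliation in terms of the Siegel upper half space
$\fH_2$. A point $\tau\in\fH_2$ gives the Lagrangian plane
$\{(u,u\tau)\}\subset\CC^4$, where $u$ runs through the row vectors.
Let $\cS$ be the manifold of pairs consisting of such a plane and a line
in it, and let $\rho\colon\cS\to\PP^3$ be the map that retains the line.
The group ${\rm Sp}(4,\RR)$ acts and $\rho$ is an equivariant
submersion.

We write the line as $u\xi=0$ with $\xi$ a non-zero column vector. Then
$\cS=\fH_2\times\PP^1$, and the action is given by
$$
(\tau,\xi)\longmapsto
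\bigl((a\tau+b)(c\tau+d)^{-1},\,(c\tau+d)^{-t}\xi\bigr).
$$
The fibres of $\rho$ are the curves $s\mapsto(\tau+s\,\xi\xi^t,[\xi])$.
Let $V(\tau,\xi)$ be the tangent vector of this curve at $s=0$. Since
$d\tau$ transforms into $(c\tau+d)^{-t}\,d\tau\,(c\tau+d)^{-1}$, the
assignment $(\tau,\xi)\mapsto V(\tau,\xi)$ is equivariant.

Let $\Gamma[4]\subset{\rm Sp}(4,\ZZ)$ be the principal congruence
subgroup of level $4$. The smooth quasi-projective variety
$Y=\Gamma[4]\backslash\cS$ is the bundle of lines in the Hodge bundle.
A general point of $Y$ determines a curve of genus $2$, a numbering of
its Weierstrass points and, up to a scalar, a differential with two
simple zeros. We can write these data in the form above by placing the
zeros over $x=\infty$, and then $z\in W$ is unique up to a scalar. This
defines a cover
\begin{equation}\label{cover}
p\colon Y\dashrightarrow X .
\end{equation}
The map $\rho$ sends a differential to its periods. By Lemma
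\ref{isoperiodic} the foliation $p^*\cF$ is therefore the regular
foliation induced by the fibres of $\rho$.

We shall use the vanishing theorem of Freitag \cite{Freitag}. It states
that if there is a non-zero holomorphic modular form for
${\rm Sp}(2g,\ZZ)$ whose weight is a non-trivial irreducible
representation of ${\rm GL}(g,\CC)$ of highest weight
$\lambda_1\geq\cdots\geq\lambda_g$, then $\lambda_g\geq1$.

\begin{proof}[Proof of Theorem \ref{main}, part {\rm iii)}]
Let $\sigma$ be a non-zero section of $K_\cF^{\otimes k}$ with $k\geq1$.
The map $p$ is a morphism outside a set of codimension two, and we saw
that $\cF$ satisfies the hypothesis of Lemma \ref{criterion}. So
$\sigma$ pulls back to a regular section of $K_{p^*\cF}^{\otimes k}$ on
all of $Y$. Let $\sigma'$ be the product of its translates under
${\rm Sp}(4,\ZZ)/\Gamma[4]$. It is a non-zero invariant section of
$K_{p^*\cF}^{\otimes l}$ for some $l\geq1$. The function
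$$
f(\tau,\xi)=\bigl\langle\sigma',V(\tau,\xi)^{\otimes l}\bigr\rangle
$$
is holomorphic, invariant under ${\rm Sp}(4,\ZZ)$ and homogeneous of
degree $2l$ in $\xi$. It is thus a polynomial in $\xi$, and its
coefficients form a non-zero Siegel modular form of weight
${\rm Sym}^{2l}$. The highest weight is $(2l,0)$, and this contradicts
Freitag's theorem.
\end{proof}

\begin{corollary}
For $k\geq1$ no complex hypersurface of degree at most $2k$ in $\PP^4$
has multiplicity at least $k$ at all sixteen points.
\end{corollary}

\section{Foliations on Characteristic Bundles}\label{characteristic}
We now put the map $\rho$ in a general setting. Let $\cD=G/K$ be an
irreducible bounded symmetric domain of rank at least $2$, with $G$ a
connected real form of a connected complex simple group $G_\CC$. Let
$$
\fg=\mathfrak m^-\oplus\mathfrak k\oplus\mathfrak m^+
$$
be the usual decomposition of the Lie algebra of $G_\CC$. We fix a
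maximal torus $T\subset K$ and a system of positive roots that contains
the roots of $\mathfrak m^+$. There is one non-compact simple root
$\alpha$. It is long, and the roots of $\mathfrak m^+$ are the positive
roots that involve it. Let $I$ be the set of neighbours of $\alpha$ in
the Dynkin diagram.

For a set $J$ of simple roots let $P_J$ be the parabolic subgroup that
contains the negative Borel subgroup and for which the weights of the
tangent space of $G_\CC/P_J$ at the base point are the positive roots
involving an element of $J$. The domain $\cD$ is open in
$G_\CC/P_{\{\alpha\}}$. We let $\cS$ be its inverse image in
$G_\CC/P_{I\cup\{\alpha\}}$, with base point $o$. Then $G$ acts
transitively on $\cS$ with compact stabilizer, and there are equivariant
submersions
$$
\pi\colon\cS\to\cD,\qquad\rho\colon\cS\to Z=G_\CC/P_I .
$$
For $G={\rm Sp}(4,\RR)$ we recover the situation of Section
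\ref{periods}.

For a root $\beta$ let $G_\beta\subset G$ be the corresponding connected
subgroup of dimension $3$. If $\beta$ is a weight of $T_o\cS$, the orbit
$G_\beta\,o$ is a holomorphic curve tangent to $\fg_\beta$. It is a
projective line if $\beta$ is compact and a disc otherwise. The only
positive root that involves $\alpha$ and no element of $I$ is $\alpha$
itself. So the fibres of $\rho$ are curves. The one through $o$ maps
isomorphically onto $\cD\cap\fg_\alpha$ in the Harish-Chandra
realization $\cD\subset\mathfrak m^+$, and hence it is the disc
$G_\alpha\,o$. In particular the fibres of $\rho$ are connected.

For a torsion-free lattice $\Gamma\subset G$ these fibres define a
regular foliation $\cF_\Gamma$ on $X_\Gamma=\Gamma\backslash\cS$, which
is Mok's characteristic bundle of $\Gamma\backslash\cD$. By
\cite{Borel2} one can choose $\Gamma$ cocompact.

\begin{theorem}\label{regular}
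Let $\Gamma$ be cocompact. Then $X_\Gamma$ is projective, the canonical
bundle of $\cF_\Gamma$ is nef and $\nu(\cF_\Gamma)=2h^\vee-3$, with
$h^\vee$ the dual Coxeter number of $\fg$. No positive multiple of the
canonical bundle is numerically equivalent to an effective divisor. In
particular $\kappa(\cF_\Gamma)=-\infty$.
\end{theorem}

The numbers are as follows.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$G$ & range & $\dim X_\Gamma$ & $\nu(\cF_\Gamma)$\\
\hline
${\rm SU}(p,q)$ & $p,q\geq2$ & $pq+p+q-2$ & $2p+2q-3$\\
${\rm SO}^*(2r)$ & $r\geq4$ & $r(r+3)/2-4$ & $4r-7$\\
${\rm Sp}(2g,\RR)$ & $g\geq2$ & $g(g+3)/2-1$ & $2g-1$\\
${\rm SO}^0(2,m)$ & $m\geq3$ & $2m-2$ & $2m-3$\\
$E_{6(-14)}$ & & $26$ & $21$\\
$E_{7(-25)}$ & & $43$ & $33$\\
\hline
\end{tabular}
\end{center}

\begin{proof}
We write $L$ for the canonical bundle of $\cF_\Gamma$. On $\cS$ it is
homogeneous, with weight $-\alpha$ at $o$. Let $\Theta$ be the curvature
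of a $G$-invariant metric on it. Since $\Theta$ is $T$-invariant, it is
diagonal at $o$ with respect to the root spaces. On the curve
$G_\beta\,o$ it equals $-(\alpha,\beta)/(\beta,\beta)$ times the
curvature of the tangent bundle of this curve with its invariant metric.
So the entry of $\Theta$ on $\fg_\beta$ is a positive multiple of
$$
-(\alpha,\beta)\ \hbox{ if $\beta$ is compact},\qquad
(\alpha,\beta)\ \hbox{ if $\beta$ is non-compact},
$$
cf.\ \cite{GS}. For a compact positive root we have
$(\alpha,\beta)\leq0$, with strict inequality precisely when $\beta$
involves an element of $I$, that is, when $\beta$ is a weight of the
fibre of $\pi$. For a non-compact positive root we have
$(\alpha,\beta)\geq0$, since $\alpha+\beta$ is not a root. Thus $\Theta$
is semi-positive, and positive on the fibres of $\pi$.

It follows that the sum of $L$ and the pull-back of the canonical bundle
of $\Gamma\backslash\cD$ is positive, so $X_\Gamma$ is projective. It
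also follows that $L$ is nef and that $\nu(\cF_\Gamma)$ is the rank of
$\Theta$, which is the number of positive roots not orthogonal to
$\alpha$. This number does not change if we replace $\alpha$ by the
highest root $\theta$, which is conjugate to it. In the identity
$$
\sum_{\beta>0}\langle\beta,\theta^\vee\rangle=2h^\vee-2
$$
all terms are $0$ or $1$, except for the term $2$ coming from
$\beta=\theta$. So the rank is $2h^\vee-3$.

The extended Dynkin diagrams show that $(\alpha,\theta)\neq0$ only when
$\cD$ is a ball. In our case $\Theta$ therefore vanishes on the disc
$\Delta=G_\theta\,o$ and on all its translates. Let $\sigma$ be a
non-zero section of $L^{\otimes k}\otimes L_0$, where $k\geq1$ and $L_0$
is numerically trivial. We give $L_0$ a flat metric and put
$u=\|\sigma\|^2$. Then $u$ is subharmonic on every translate of
$\Delta$.

We view $u$ as the function $g\mapsto u(g\,o)$ on the compact manifold
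$\Gamma\backslash G$. Let $\xi_1,\xi_2$ be an orthonormal basis of the
real points of $\fg_\theta\oplus\fg_{-\theta}$, regarded as
left-invariant vector fields. The curves $\exp(t\xi_i)\,o$ are
orthogonal geodesics of $\Delta$ with the same speed. Hence
$(\xi_1^2+\xi_2^2)u\geq0$, and
$$
0\leq\int_{\Gamma\backslash G}u\,(\xi_1^2+\xi_2^2)u
=-\int_{\Gamma\backslash G}\bigl((\xi_1u)^2+(\xi_2u)^2\bigr).
$$
So $u$ is invariant under $\exp(\RR\xi_1)$. By Moore's theorem
\cite{Moore} an unbounded subgroup of the simple group $G$ acts
ergodically on $\Gamma\backslash G$, and $u$ is a non-zero constant. But
then $\sigma$ is a frame of constant length and $\Theta=0$, a
contradiction.
\end{proof}

\begin{remark}
The key step in Brunella's argument for surfaces is that the kernel of
the curvature is a holomorphic foliation, namely the second Hilbert
modular foliation. This is what fails here. The kernel of $\Theta$
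contains $\fg_\theta$, which generates the whole tangent space under the
negative Borel subalgebra, so it is not a holomorphic subbundle.
\end{remark}

\section{Intermediate Foliations}\label{between}
In this section $\Gamma$ is either a cocompact torsion-free lattice in
$G$ or the group $\Gamma[4]\subset{\rm Sp}(4,\RR)$. In both cases
$X_\Gamma$ and $\cF_\Gamma$ are algebraic. For $J\subset I$ the fibres
of $\cS\to G_\CC/P_J$ define a foliation $\cG_J$ on $X_\Gamma$ that
contains $\cF_\Gamma$. We have $\cG_I=\cF_\Gamma$, and $\cG_\emptyset$
is the foliation with a single leaf.

\begin{theorem}\label{intermediate}
Let $p\colon X'\dashrightarrow X_\Gamma$ be a cover. Every algebraic
foliation on $X'$ that contains $p^*\cF_\Gamma$ equals $p^*\cG_J$ for
some $J\subset I$.
\end{theorem}

The idea is to push the foliation down to the space of leaves
$\Omega=\rho(\cS)$, which is a connected open subset of $Z$. There it is
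invariant under $\Gamma$. We show that it is algebraic, and it is then
invariant under $G_\CC$. We begin with two lemmas.

\begin{lemma}\label{curve}
The open set $\Omega$ contains a smooth projective curve with ample
normal bundle.
\end{lemma}

\begin{proof}
The map $\rho$ embeds the fibre $K\,o$ of $\pi$. Its image
$F\subset\Omega$ is a projective manifold of positive dimension. By
means of the Killing form the cotangent space of $Z$ at a point $z$ is
the nilradical $\mathfrak n_z\subset\fg$ of the Lie algebra of the
stabilizer of $z$. The intersection of the $\mathfrak n_z$ for $z\in F$
is stable under $K$. So it is the sum of an ideal of $\mathfrak k$ and
of some of the irreducible modules $\mathfrak m^\pm$. But
$\mathfrak n_{\rho(o)}$ contains neither $\fg_\alpha$ nor
$\fg_{-\alpha}$, nor a non-zero semisimple element. Hence the
intersection is zero.

It is then already zero for finitely many points of $F$. Let $C\subset
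F$ be a smooth connected projective curve through these. A section of
$T_Z^*|_C\subset C\times\fg$ is constant, hence zero. So $T_Z|_C$ is
globally generated and has no trivial quotient. By Gieseker's lemma
\cite[Prop.\ 6.1.7]{Lazarsfeld} it is ample, and so is its quotient, the
normal bundle.
\end{proof}

The next lemma is a standard consequence, cf.\ \cite{Hartshorne}.

\begin{lemma}\label{algebraic}
Every meromorphic function on $\Omega$ is algebraic over $\CC(Z)$.
\end{lemma}

\begin{proof}
Let $g$ be such a function and let $t_1,\ldots,t_r$ be a transcendence
basis of $\CC(Z)$. Using their polar divisors we can regard
$1,g,t_1,\ldots,t_r$ as sections of one line bundle $M$ on $\Omega$. Let
$C$ be as in Lemma \ref{curve}, with normal bundle $N$ of rank $r-1$.
Filtering by the order of vanishing along $C$ we find
$$
h^0(\Omega,M^{\otimes k})\leq
\sum_{j\geq0}h^0(C,M^{\otimes k}\otimes{\rm Sym}^jN^*).
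$$
The maximal slope of the $j$th bundle on the right is
$k\deg(M|_C)-j\mu$, where $\mu>0$ is the minimal slope of $N$. So there
are $O(k)$ non-zero terms, and each is $O(k^{r-1})$. The number of
monomials of degree at most $k$ in $g,t_1,\ldots,t_r$ grows like
$k^{r+1}$. For large $k$ they are therefore linearly dependent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intermediate}]
Let $\cG$ be a foliation of codimension $c\geq1$ on $X'$ that contains
$p^*\cF_\Gamma$, and let $e$ be the degree of $p$. Near a general point
of $X_\Gamma$ it has $e$ branches. Each is defined, up to a factor, by a
decomposable element $\eta_i$ of the $c$th exterior power of the
conormal bundle of $\cF_\Gamma$. The line spanned by the symmetric
product $\eta_1\cdots\eta_e$ is a single-valued rational function of the
point. On $\cS$ the conormal bundle is $\rho^*T_Z^*$. We thus obtain a
$\Gamma$-equivariant meromorphic map over $Z$
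$$
\psi\colon\cS\dashrightarrow
\PP\bigl({\rm Sym}^e(\wedge^cT_Z^*)\bigr),
$$
where $\PP$ denotes the bundle of lines.

Each branch of $\cG$ is integrable and contains the tangents to the
fibres of $\rho$, so it is locally the pull-back of a foliation on an
open subset of $Z$. Hence $\psi$ is locally constant along the fibres.
Since $\rho$ is a submersion with connected fibres, $\psi$ descends to a
meromorphic map on $\Omega$. Let $\Sigma$ be the Zariski closure of its
image. It is irreducible and dominates $Z$, and its function field
embeds in the field of meromorphic functions on $\Omega$. By Lemma
\ref{algebraic} we have $\dim\Sigma=\dim Z$.

The variety $\Sigma$ is stable under $\Gamma$, and $\Gamma$ is Zariski
dense in $G_\CC$ by Borel's density theorem \cite{Borel1}. So $\Sigma$
is stable under $G_\CC$, and all fibres of $\Sigma\to Z$ are finite. The
stabilizer of a point $z\in Z$ is connected and hence fixes every point
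of the fibre over $z$. For general $z\in\Omega$ it thus preserves the
line through $\eta_1\cdots\eta_e$. By unique factorization, and again by
connectedness, it preserves the line through each $\eta_i$.

The tangent space of each branch therefore projects to a subspace of
$T_zZ$ that is invariant under the stabilizer. There are only finitely
many such subspaces, since the weights of $T_zZ$ have multiplicity one.
So each branch agrees on an open set with the pull-back of a
$G_\CC$-invariant distribution on $Z$. This distribution is integrable.
It thus corresponds to a subalgebra of $\fg$ containing the Lie algebra
of $P_I$, and such a subalgebra is the Lie algebra of some $P_J$ with
$J\subset I$. Hence $\cG$ and $p^*\cG_J$ agree on an open set, and so
everywhere.
\end{proof}

\begin{corollary}\label{notpolydisc}
The foliation $\cF_\Gamma$ does not come from a polydisc. If $G$ is not
locally isomorphic to a group ${\rm SU}(p,q)$, then on no cover of
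$X_\Gamma$ is there a foliation strictly between the pull-back of
$\cF_\Gamma$ and the tangent bundle.
\end{corollary}

\begin{proof}
In the situation of Definition \ref{polydisc} the equation
$\varphi^*dw_j=0$ defines an algebraic foliation of codimension one that
contains $p^*\cF_\Gamma$. But the codimension of $\cG_J$ is the
dimension of $G_\CC/P_J$, and this is not $1$ because $\fg$ is simple of
rank at least $2$. For the second statement note that outside type $A$
the root $\alpha$ is an end of the Dynkin diagram, so that $I$ has one
element.
\end{proof}

In the second case $\cF_\Gamma$ does not lie over any foliation by
curves in lower dimension $d\geq2$. Indeed, the inverse image of such a
foliation would be an intermediate foliation of codimension $d-1$.

\begin{proof}[End of the proof of Theorem \ref{main}]
Given a cover $X'$ of $X$, choose a cover that dominates both $X'$ and
the cover $Y=X_{\Gamma[4]}$ of \eqref{cover}. A foliation of rank $2$ or
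$3$ on $X'$ containing the pull-back of $\cF$ would give one on this
common cover, against Corollary \ref{notpolydisc}. This proves iv). In
particular no cover carries a foliation of codimension one containing
the pull-back of $\cF$, so $\cF$ does not come from a polydisc.
\end{proof}

\section{Examples with Dense Leaves}
The foliation of Theorem \ref{main} has invariant surfaces on which it
restricts to a Hilbert modular foliation. These are the loci of
eigenforms for real multiplication, see \cite{McM1}. One might hope that
such subvarieties are always present when abundance fails. We finish by
showing that they are not.

Let $p,q\geq2$ be such that $N=p+q$ is prime. Take an imaginary
quadratic field $k$ and a central division algebra $D$ of degree $N$
over $k$, with invariants $1/N$ and $-1/N$ at two conjugate finite
places and split elsewhere. It has an involution of the second kind.
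After twisting the involution by a hermitian element we may assume that
its signature is $(p,q)$. The special unitary group $\mathbf G$ of $D$
is anisotropic over $\QQ$ and $G=\mathbf G(\RR)={\rm SU}(p,q)$. A
torsion-free arithmetic subgroup $\Gamma$ of $\mathbf G(\QQ)$ is
therefore a cocompact lattice in $G$.

\begin{theorem}
For these lattices every leaf of $\cF_\Gamma$ is dense in $X_\Gamma$ for
the analytic topology. Thus $\cF_\Gamma$ is a regular non-abundant
foliation that does not come from a polydisc and has no non-empty proper
invariant subvariety.
\end{theorem}

\begin{proof}
The leaf through $g\,o$ is the image of $gG_\alpha$. So it suffices to
show that $\Gamma U$ is dense in $G$ for $U=gG_\alpha g^{-1}$. The group
$U$ is generated by unipotent one-parameter subgroups. By the theorems
of Ratner \cite{Ratner} and Shah \cite[Prop.\ 3.2]{Shah} the closure of
$\Gamma U$ is $\Gamma\,\mathbf L(\RR)^0$, where $\mathbf L$ is the
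smallest algebraic subgroup of $\mathbf G$ over $\QQ$ that contains $U$.

The Lie algebra $\mathfrak l$ of $\mathbf L$ over $\QQ$ is a non-abelian
Lie subalgebra of $D$. Since $N$ is prime, every proper $k$-subalgebra
of $D$ is a field. Hence $\mathfrak l$ generates $D$ over $k$, and
$\mathfrak l\otimes\CC\subset\mathfrak{sl}_N$ acts irreducibly on
$\CC^N$. It contains a conjugate of $\fg_\alpha$, hence a nilpotent
matrix of rank one. An irreducible Lie subalgebra of $\mathfrak{sl}_N$
that contains such a matrix is $\mathfrak{sl}_N$ or $\mathfrak{sp}_N$,
see \cite[Ch.\ 1]{Katz}. As $N$ is odd we get $\mathbf L=\mathbf G$. The
other assertions follow from Theorem \ref{regular} and Corollary
\ref{notpolydisc}.
\end{proof}

The smallest case is $(p,q)=(2,3)$, where $X_\Gamma$ has dimension $9$
and $\nu(\cF_\Gamma)=7$. Between the theorem of Brunella and McQuillan
and Theorem \ref{main} one dimension remains.

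\begin{question}
Let $\cF$ be a foliation by curves on a projective threefold, with
canonical singularities and nef canonical bundle. If $\cF$ is not
abundant, does it come from a polydisc?
\end{question}

\end{document}
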